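# Asymptotic geometry of random hives: the edge and the Airy process

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hive is a Gelfand-Tsetlin pattern which obeys one further family of interlacing constraints. Hives describe the spectrum of a sum of two Hermitian matrices, just as patterns describe the minors of one matrix. No determinantal structure is known for random hives.

We consider random real hives with two prescribed sides, whose empirical distributions converge to general measures. We parameterise the asymptotic frozen boundary along a prescribed side in terms of the Cauchy transforms of these measures. We then prove that the fluctuations about this curve converge to the Airy process. In particular, this holds for hives with GUE sides.

## 1. Introduction

### 1.1. Random Gelfand-Tsetlin patterns and random hives

This paper studies the boundary of a large random interlaced particle system. We first describe the system, and then compare it with those studied earlier.

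A *row* of length $k$ is a vector $y_1\ge\dots\ge y_k$. A *(Gelfand-Tsetlin) pattern* of depth $n$ is a sequence of rows $y^{(1)},\dots,y^{(n)}$, of lengths $1,\dots,n$, with $y_i^{(k+1)}\ge y_i^{(k)}\ge y_{i+1}^{(k+1)}$. The patterns with top row $y$ have volume proportional to $\Delta(y):=\prod_{i<j}(y_i-y_j)$.

For rows of equal length, write $y\prec\tilde y$ if $\tilde y_1\ge y_1\ge\tilde y_2\ge\dots\ge\tilde y_k\ge y_k$. The *strip* of this pair is the set $S:=\bigcup_i[y_i,\tilde y_i]$. We write $S(I)$ for the length of $S\cap I$, and put $S(x):=S((x,\infty))$ and $S(f):=\int_Sf$.

**Definition 1.1.** Fix rows $\lambda,\mu$ of length $n$, each with distinct entries, and with $\mu_n>0$. A *hive* is a chain $\lambda=\lambda^0\prec\lambda^1\prec\dots\prec\lambda^n=:\nu$ whose strips satisfy
$$S_a(\mathbb R)=\mu_a\ \text{ for all }a,\qquad S_1(x)\ge\dots\ge S_n(x)\ \text{ for all }x.$$
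The *random hive* has density proportional to $\Delta(\nu)$. Its *edge* is the function $Y(x):=S_1(x)$.

The condition $\mu_n>0$ is only a normalisation. Adding a constant to $\mu$ adds that constant to $Y(x)$ for $x\le\lambda_1$.

These chains are real Littlewood-Richardson tableaux. The numbers $\kappa_a^{(p)}:=\sum_{i\le p}(\lambda_i^a-\lambda_i^{a-1})$ form a pattern with top row $\mu$. The sums $\lambda_1+\dots+\lambda_p+\kappa_1^{(p)}+\dots+\kappa_a^{(p)}$ form a hive in the sense of Knutson and Tao [15]. Our measure is the one induced by the uniform measure on augmented hives, and $\nu$ is distributed as the spectrum of the sum of independent, uniformly rotated matrices with spectra $\lambda$ and $\mu$ (see [20]).

Note that $Y(\lambda_p)=\kappa_1^{(p)}$ is the rightmost particle on row $p$. The graph of $Y$ is the outermost path of the associated honeycomb. Beyond it the honeycomb is frozen, and consists of the parallel rays prescribed by $\lambda$.

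When the gaps of $\lambda$ exceed $\mu_1-\mu_n$, the extra constraints are void, and hives are just patterns with top row $\mu$. Uniform patterns are determinantal. Duse and Metcalfe [6] parameterised their asymptotic edge for a general top row, in the integer setting. Airy fluctuations were proved in [22, 7]. They are now known for lozenge tilings of generic polygons [1], and for the domain-wall six-vertex model [27].

The results for hives are macroscopic. They include a large deviation principle [19], concentration and convergence for GUE sides [20, 18], and strict convexity of the surface tension [28]. Tracy-Widom fluctuations are known for the boundary entry $\nu_1$ [2, 13], which is an eigenvalue of a random matrix. We know of no earlier description of the frozen boundary of a hive, or of its fluctuations.

### 1.2. Motivation and statement of the main result

We ask whether the explicit edge of [6], and its universal fluctuations, survive the passage from patterns to hives. We assume:

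**Hypothesis 1.1.** All $\lambda_i/n$ and $\mu_i/n$ lie in a fixed bounded set. Moreover:

1. There is a Hölder continuous probability density $\rho$ on $\mathbb R$, with $\{\rho>0\}=(a_-,a_+)$, such that $\#\{i:\lambda_i\le nx\}=n\int_{-\infty}^x\rho+O(n^{1/20})$ uniformly in $x$.
2. $\sigma_n:=\frac1n\sum_i\delta_{\mu_i/n}$ converges weakly to a measure $\sigma$ which is not a point mass, and $\mu_1/n\to b:=\max\operatorname{Supp}(\sigma)$.

Let $C_\sigma(w):=\int\frac{\sigma(dx)}{w-x}$, and define $C_\rho$ similarly, using boundary values from above on $\mathbb R$. For $c\in(a_-,a_+)$ and $0<u<C_\sigma(b+)$, define
$$R(u):=C_\sigma^{-1}(u)-\frac1u,\qquad \Xi(c,u):=\frac1\pi\int_c^\infty\arg\big(u-C_\rho(x)\big)\,dx,\qquad F(c,u):=R(u)+\Xi(c,u),$$
with $\arg\in[0,\pi]$. Thus $R$ is the $R$-transform of $\sigma$, and $\Xi$ is the tail of a Krein spectral shift. Define $R_n$ from $\sigma_n$ in the same way.

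**Definition 1.2.** The *edge curve* is $\mathcal Y(c):=\inf_uF(c,u)$. Define $\mathcal Y_n$ similarly, with $R_n$ in place of $R$. We call $c$ *regular* if $F(c,\cdot)$ has a critical point, $v_c$. In that case put
$$T_c:=\tfrac12\,\partial_u^2F(c,v_c),\qquad \omega_c:=\frac{\rho(c)}{|v_c-C_\rho(c)|^2}.$$

Lemma 2.1 shows that $v_c$ is unique and that $T_c>0$. It also shows that every $c$ is regular when, for example, $\sigma$ has a square-root edge. Let $\mathcal A$ denote the stationary Airy$_2$ process.

**Theorem 1.1.** *Assume hypothesis 1.1, let $c$ be regular, and put $c_n(r):=c+2T_c^{2/3}\omega_c^{-1}n^{-1/3}r$. Then*
$$\frac{Y(nc_n(r))-n\mathcal Y_n(c_n(r))}{(T_c\,n)^{1/3}}\ \longrightarrow\ \mathcal A(r)$$
*in the sense of finite-dimensional distributions. In particular, $Y(nc)/n\to\mathcal Y(c)$ in probability, and the fluctuations of $Y(nc)$ converge to the GUE Tracy-Widom law.*

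A reflection of the hive exchanges the two prescribed sides, up to sign, so there is a corresponding theorem along the side $\mu$. We do not treat the free side $\nu$, or integer hives.

The proof is organised as follows. In section 2 we express $Y$ as a passage time through a uniform pattern with top row $\lambda$, combined with the rightmost particles of an independent pattern with top row $\mu$. The environment of this passage problem is strongly correlated. In section 3 we show that random strips on its rows are locally Brownian. In section 4 we use such strips to build exact martingales, whose limits are the minors in a Fredholm determinant for the Airy process. The appendix treats the second pattern.

Several ideas come from earlier work. Our insertion is RSK column insertion, written as a box-ball carrier [26]. Corollary 2.4(a) is a relative of the octahedron formula of Speyer used in [20]. Corollary 2.4(b) is a Burke property in the spirit of [21], and the one-strip martingale is analogous to the identity of Rains [25] and Emrah, Janjigian and Seppäläinen [8]. The determinant is due to Quastel and Remenik [24] and Matetski, Quastel and Remenik [16]. We also use the method of characteristics, as in [12], and resampling, as in [4]. Passage times across non-intersecting lines were studied, to leading order, in [5].

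## 2. Geometry

### 2.1. The edge curve

**Lemma 2.1.** *Fix $c\in(a_-,a_+)$.*

*(a) $F(c,\cdot)$ has at most one critical point. It is the global minimum, and $\partial_u^2F>0$ there.*

*(b) For $w>b$, the point $u=C_\sigma(w)$ is critical if and only if*
$$\int_{a_-}^c\frac{\rho(x)\,dx}{|C_\sigma(w)-C_\rho(x)|^2}=\frac1{|C_\sigma'(w)|}.$$

*(c) If $\sigma(\{b\})=0$ and $C_\sigma'(b+)=-\infty$, then $c$ is regular.*

*Proof.* Consider (a). Cauchy-Schwarz gives $(1/C_\sigma)''<0$ on $(b,\infty)$. So $R$ has positive second derivative as a function of $1/u$. Also $\Xi$ is convex in $1/u$, by lemma 3.1(c) and equation (7) below. This gives (a).

Consider (b) and (c). Since $\Xi(a_-,u)=1/u$,
$$u^2\partial_uF=\int_{a_-}^c\frac{u^2\rho(x)\,dx}{|u-C_\rho(x)|^2}-\frac{C_\sigma(w)^2}{|C_\sigma'(w)|},$$
which gives (b). This expression tends to $-1$ as $w\to\infty$. Under the assumptions of (c), the last term tends to $0$ as $w\downarrow b$, while the integral stays bounded away from $0$. ∎

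Part (b) parameterises the edge curve by $w$.

### 2.2. Insertion, and the edge as a passage time

Let $\mathbf y$ be a pattern of depth $n$. Define
$$H_k:=[y_1^{(k)},\infty)\cup\bigcup_{i<k}[y_{i+1}^{(k)},y_i^{(k-1)}],$$
and let $H_k(x',x)$ be the length of $H_k\cap(x',x)$. To *insert* $\xi\in[0,\infty)^n$ in $\mathbf y$, set $S^{(0)}:=0$ and
$$S^{(k)}(x):=\max\Big\{\xi_1+\dots+\xi_k-H_k(-\infty,x),\ \sup_{x'\le x}\big[S^{(k-1)}(x')-H_k(x',x)\big]\Big\}.\tag{1}$$

**Lemma 2.2.** *(a) $S^{(k)}$ is the strip of a pair $y^{(k)}\prec\tilde y^{(k)}$. It has total length $\xi_1+\dots+\xi_k$, and $\tilde{\mathbf y}$ is a pattern.*

*(b) For fixed $y^{(k)}$, the map $(y^{(1)},\dots,y^{(k-1)},\xi_1,\dots,\xi_k)\mapsto(\tilde y^{(1)},\dots,\tilde y^{(k)})$ is a bijection onto the patterns with $\tilde y^{(k)}\succ y^{(k)}$. It and its inverse are piecewise linear with integer coefficients.*

*(c) Up to null sets, $S^{(k)}\subset H_k$ and $S^{(k-1)}\subset\tilde H_k$. The last two sets coincide wherever $L(x):=S^{(k)}(x)-S^{(k-1)}(x)$ is positive.*

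*Proof.* We use induction on $k$. Fix $y:=y^{(k)}$ and $z:=\tilde y^{(k-1)}$, with $y_0=z_0=\infty$ and $z_k=-\infty$. Define
$$J_i:=[\max(y_{i+1},z_{i+1}),\ \min(y_i,z_i)],\qquad 0\le i<k.$$
The constraints on $y^{(k-1)}$ are $y_i^{(k-1)}\in J_i$ for $i\ge1$. Those on $\tilde y^{(k)}$ are $\tilde y^{(k)}_{i+1}\in J_i$ for $i\ge0$.

Outside $\bigcup J_i$, the sets $H_k$ and $S^{(k-1)}$ coincide. In $J_i$, the set $H_k$ is an initial segment, of length $d$ say, and $S^{(k-1)}$ is the remainder. By equation (1), $L$ starts at $\xi_k$, has derivative $1_{S^{(k-1)}}-1_{H_k}$, and is reflected at $0$.

Suppose that $L$ enters $J_i$ with value $l$. Then $S^{(k)}$ occupies the initial segment of $J_i$ of length $\min(l,d)$, and we let $\tilde y^{(k)}_{i+1}$ be its end-point. For $i\ge1$, $L$ leaves $J_i$ with value $(l-d)_++|J_i|-d$. The map
$$(l,d)\mapsto\big((l-d)_++|J_i|-d,\ \min(l,d)\big)$$
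is a piecewise unimodular bijection of $[0,\infty)\times[0,|J_i|]$. Finally, $\tilde y_1^{(k)}=\min J_0+l$. This gives (a) and (b). Part (c) follows from $1_{S^{(k)}}=1_{S^{(k-1)}}-L'$ and $1_{\tilde H_k}=1_{H_k}+L'$. ∎

Fix $\gamma_n:\mathbb R\to[-\infty,\infty)$, finite at finitely many points. Define passage times by
$$\gamma_{k-1}(x'):=\sup_{x\ge x'}\big[\gamma_k(x)-H_k(x',x)\big],\qquad\beta(k):=\gamma_{k-1}(-\infty),\qquad\beta(0):=\sup\gamma_n.\tag{2}$$
Let $\Gamma_k$ be the ordered set consisting of $\mathbb R$, traversed from $+\infty$ to $-\infty$, followed by *sites* $\langle k+1\rangle,\dots,\langle n\rangle$. Put $\gamma_k(\langle j\rangle):=\beta(j)$.

Now insert $\xi^1,\dots,\xi^\ell$ successively. Define increasing functions $U_i$ on $\Gamma_k$ by
$$U_i(x):=S_i^{(k)}(x),\qquad U_i(\langle j\rangle):=\xi_1^i+\dots+\xi_j^i.$$
Write $t-:=t$ for real $t$, and $\langle j\rangle-:=\langle j-1\rangle$.

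**Lemma 2.3.** *The following quantities do not depend on $k\in\{0,\dots,n\}$:*
$$D_0:=\sup_{t\in\Gamma_k}[\gamma_k(t)+U_1(t)],\qquad D_i:=\sup_{t\in\Gamma_k}[U_{i+1}(t)-U_i(t-)]\quad(1\le i<\ell).$$

*Proof.* For $D_0$, substitute equation (1) and use equation (2).

For $D_i$, write $S:=S_i$ and $S':=S_{i+1}$. We evaluate $N:=\sup_x[S'^{(k)}(x)-S^{(k-1)}(x)]$ in two ways.

First, since $S^{(k-1)}\subset\tilde H_k$, the function $\tilde H_k(x',x)+S^{(k-1)}(x)$ increases in $x\ge x'$. Equation (1) for $S'$ therefore gives
$$N=\max\Big\{U_{i+1}(\langle k\rangle)-U_i(\langle k-1\rangle),\ \sup_x\big[S'^{(k-1)}(x)-S^{(k-1)}(x)\big]\Big\}.$$

Second, by lemma 2.2(c), $S'^{(k)}(x)-S^{(k-1)}(x)$ increases wherever $L>0$. Also $L\ge0$, and $L=0$ for large $x$. So the supremum may be taken over $\{L=0\}$, and $N=\sup_x[S'^{(k)}(x)-S^{(k)}(x)]$. ∎

From now on, $\mathbf y$ is a uniform pattern with top row $\lambda$, and $\mathcal F_k$ is generated by $y^{(k)},\dots,y^{(n)}$. Let $\alpha(j)$ be the rightmost particle on row $j$ of an independent uniform pattern with top row $\mu$, with $\alpha(0):=0$. A *strip of rate $u$* on a row $y$ is the strip of $y\prec\tilde y$, where $\tilde y$ has density proportional to $e^{-u\sum\tilde y_i}\Delta(\tilde y)$.

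**Corollary 2.4.** *(a) $\sup_x[\gamma_n(x)+Y(x)]$ has the same law as $\max_{0\le j\le n}[\beta(j)+\alpha(j)]$.*

*(b) Let the $\xi_j^i$ be independent exponentials of rate $u$. Given $\mathcal F_k$, the strips $S_1^{(k)},\dots,S_\ell^{(k)}$ are successive strips of rate $u$ starting from $y^{(k)}$. They are independent of the $\xi_j^i$ with $j>k$.*

*Proof.* Consider (a). Take $\ell=n$, and restrict to arrays with $U_a(\langle n\rangle)=\mu_a$ and $D_1=\dots=D_{n-1}=0$. At level $0$, this says that the numbers $U_a(\langle j\rangle)$ form a pattern with top row $\mu$. At level $n$, it says that the strips form a hive.

Insertion therefore maps pairs of patterns bijectively to pairs consisting of a hive and a pattern with top row $\nu$. It is piecewise unimodular, so it preserves Lebesgue measure on these polytopes. Hence the hive has density proportional to $\Delta(\nu)$. Now evaluate $D_0$ at levels $n$ and $0$.

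Part (b) follows by applying lemma 2.2(b) $\ell$ times. ∎

### 2.3. Examples

**Example 1.** Dilate $\rho$ by a factor tending to infinity, keeping $\eta:=\int_c^\infty\rho$ fixed. Then $\Xi\to\eta/u$, and the edge curve becomes
$$(\mathcal Y,\eta)=\Big(w+\frac{C_\sigma(w)}{C_\sigma'(w)},\ 1+\frac{C_\sigma(w)^2}{C_\sigma'(w)}\Big).$$
This is the curve of [6] in the limit of real patterns, where $e^C-1$ becomes $C$.

**Example 2.** Let $\lambda$ and $\mu$ be independent GUE spectra, as in [20, 18]. Then $\rho$ and $\sigma$ are semicircular, with variances $s_1^2$ and $s_2^2$ say. For $c=2s_1\cos\phi$,
$$F(c,u)=s_2^2u+\frac1\pi\Big[\frac\phi u-s_1\sin\phi+\Big(s_1^2u+\frac1u-c\Big)\arg\big(s_1u-e^{-i\phi}\big)\Big].$$
Every $c$ is regular. The counting functions of GUE are within $n^{o(1)}$ of the semicircle law with overwhelming probability [9]. So theorem 1.1 applies, and $\mathcal Y_n$ may be replaced by $\mathcal Y$.

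## 3. The behaviour of a random strip

Fix a regular $c$. Let $v=v_n$ minimise $R_n+\Xi(c,\cdot)$, so that $v\to v_c$. Define
$$\varepsilon:=n^{-1/3},\quad\eta_0:=n^{1/10},\quad X_*:=nR_n'(v)=-n\partial_u\Xi(c,v),\quad k_*:=v^2X_*,\quad k_1:=\lfloor k_*/2\rfloor.$$
By Cauchy-Schwarz, $k_*/n$ converges to a point of $(0,1)$. Below, $C$ and $\delta$ denote large and small constants.

### 3.1. The mean

We consider rows $y$ of length $k\in[\delta n,n]$, with all but a bounded number of particles in $[-Cn,Cn]$. Put $G(\zeta)=G_y(\zeta):=\sum_i(\zeta-y_i)^{-1}$. Two rows are *neighbours* if their counting functions differ by a bounded amount. In that case $|G_y-G_{y'}|\le C/\operatorname{Im}\zeta$.

Cauchy's determinant, used as a Jacobian, gives the standard representation of a strip of rate $u$:
$$Q(\zeta):=\prod_i\frac{\zeta-\tilde y_i}{\zeta-y_i}=1-\frac1u\sum_i\frac{e_i}{\zeta-y_i},\tag{3}$$
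where the $e_i$ are independent exponentials of mean $1$. Since $\log Q(\zeta)=\int_S\frac{dt}{t-\zeta}$,
$$S(x)=\frac{S(\mathbb R)}2+\frac1\pi\int_0^\infty\log|Q(x+i\eta)|\,d\eta,\qquad\big|\log|Q(x+i\eta)|\big|\le2\log\Big(1+\frac{S(\mathbb R)}\eta\Big).\tag{4}$$
Define $m_y(x,u):=\mathbb ES(x)$, and
$$\Xi_y(x,u):=\frac k{2u}+\frac1\pi\int_{\eta_0}^\infty\log\Big|1-\frac{G(x+i\eta)}u\Big|\,d\eta=\frac1\pi\int_x^\infty\arg\big(u-G(x'+i\eta_0)\big)\,dx'.\tag{5}$$
Put $X_y(x):=-\partial_u\Xi_y(x,v)$. This decreases from $k/v^2$ to $0$. For an interval $I$, we write $m_y(I,u)$, $\Xi_y(I,u)$ and $X_y(I)$ for the corresponding non-negative increments.

Call $x$ *$\delta$-good* if $|v-G(x+i\eta)|\ge\delta$ and $|G(x+i\eta)|\le1/\delta$ for all $\eta\ge\eta_0$.

**Lemma 3.1.** *Let $y,y'$ be neighbours, $|x|\le Cn$ and $|u-v|\le\delta/2$.*

*(a) $m_{y'}(x,u)=m_y(x,u)+O(n^{1/2}\log n)$.*

*(b) If $x$ is good, then $m_y$ and $m_{y'}$ both equal $\Xi_y+O(n^{1/9})$ at $(x,u)$. Also $\partial_u^j\Xi_y=O(n)$ for each $j$, and $X_{y'}(x)=X_y(x)+O(\log n)$.*

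*(c) $\Xi_y(x,u)$ is convex in $1/u>0$. For an interval $I$ of good points,*
$$\Xi_y(I,u)-\Xi_y(I,v)=(v-u)X_y(I)\,(1+O(u-v)).$$

*Proof.* Put $N:=Q/\mathbb EQ-1$. For $\eta\ge1$, the bound in (4), applied to $Q$ and to $\mathbb EQ$, gives
$$\big|\log|1+N|-\operatorname{Re}N\big|\le C\log(n+S(\mathbb R))\,|N|^2.$$
Since $N$ is a centred sum of independent exponentials,
$$\big|\mathbb E\log|Q|-\log|1-G/u|\big|\le C\log n\ \frac{|\operatorname{Im}G|}{\eta\,|u-G|^2}.\tag{6}$$
In comparing $y$ with $y'$, the range $\eta\ge n^2$ contributes $O(1)$. Indeed, there the integrand of (5) is $-\operatorname{Re}G/u+O(n^2/\eta^2)$. The integral of $\operatorname{Re}G$ is a sum, over the particles, of a bounded monotone function.

Consider (a). The range $\eta\le n^{1/2}$ contributes $O(n^{1/2}\log n)$, by (4). For $n^{1/2}\le\eta\le Cn$ we have $|u-G|\ge|\operatorname{Im}G|\ge\eta/Cn$. So both (6) and the change from $y$ to $y'$ are $O(n\eta^{-2}\log n)$. For larger $\eta$, $|u-G|$ is bounded below, and the contribution is $O(\log n)$.

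Consider (b). Cut the integral at $\eta_0$ instead. Then (6) is $O(\log n\cdot\min(\eta^{-1},n\eta^{-2}))$, and the change from $y$ to $y'$ is $O(1/\eta)$. The remaining claims follow in the same way after differentiating (5).

Consider (c). Let $\varphi$ be a convex function with $\varphi'(t)=\frac12+\frac1\pi\arctan\frac{t-x}{\eta_0}$. Then
$$\Xi_y(x,u)=\operatorname{tr}\varphi(\operatorname{diag}y+u^{-1}\mathbf 1\mathbf 1^T)-\operatorname{tr}\varphi(\operatorname{diag}y),$$
which is convex in $1/u$. Finally, $-\partial_u\Xi_y(\cdot,u)$ has density $\frac1\pi|\operatorname{Im}G|/|u-G|^2$, evaluated at height $\eta_0$. This gives the last claim. ∎

Hypothesis 1.1 gives $G_\lambda(\zeta)=C_\rho(\zeta/n)+O(n^{1/20}/\operatorname{Im}\zeta)$. The argument for (b) then gives
$$\partial_u^j\Xi_\lambda(nc',u)=n\,\partial_u^j\Xi(c',u)+O(n^{1/9}),\tag{7}$$
locally uniformly in $c'\in(a_-,a_+)$ and $u>0$.

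### 3.2. The Laplace transform

For a step function $f$, with value $f_I$ on each of a bounded number of intervals $I$, define
$$\Lambda(f):=\sum_I\int_0^{f_I}m_y(I,u-s)\,ds.$$

**Lemma 3.2.** *Let $S$ be a strip of rate $u$.*

*(a) $m_y(I,u)$ decreases in $u$, and $\log\mathbb Ee^{S(f)}\le\Lambda(f)$ whenever $f<u$.*

*(b) If $u=v$, $|f|\le C\varepsilon$, and $f$ jumps only at good points of $[-Cn,Cn]$, then $\log\mathbb Ee^{S(f)}=\Lambda(f)+o(1)$.*

*Proof.* Consider (a). The density of $\tilde y$ is log-supermodular on a product of intervals, so the FKG inequality [10] applies. Each $S(I)$ increases with $\tilde y$. This gives the first claim.

Next, the derivative in $s$ of $\log\mathbb Ee^{S(f\wedge s)}$ is the mean of $S(\{f>s\})$ under the law of rate $u-s$ tilted by $e^{-S((s-f)_+)}$. The tilt is decreasing, so this mean is at most $m_y(\{f>s\},u-s)$. Equality holds in (a) for constant functions. Integrating from $s=\min f$ gives the second claim.

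Consider (b). By (a), it is enough to show that
$$\log\mathbb Ee^{S(f)}+\log\mathbb Ee^{-S(f)}\ge\Lambda(f)+\Lambda(-f)-o(1).\tag{8}$$
By lemma 3.1(b), the right hand side is $\sum_If_I^2X_y(I)+o(1)$.

Write $S(f)=\sum_j\vartheta_jS(x_j)$, where $x_j=-\infty$ is allowed. Linearising (4) in the $e_i$ leads to the coefficients
$$\phi_x(y_i):=\frac1{2\pi i}\int_{\mathcal C_x}\frac{d\zeta}{(v-G(\zeta))(\zeta-y_i)}=O(\log n),\qquad\phi_{-\infty}:=\frac1v.$$
Here $\mathcal C_x$ runs down from $x-i\eta_0$, counter-clockwise along a half-circle of radius tending to infinity, and down to $x+i\eta_0$.

Put $d_i:=\sum_j\vartheta_j\phi_{x_j}(y_i)$. Let $\mathbb E_\pm$ give the $e_i$ exponential laws of means $1\pm d_i$. The two relative entropies sum to $\sum d_i^2+o(1)$.

Under these laws, $G$ is replaced by $G\pm\sum d_i/(\zeta-y_i)$. Above a good point $\sum|\zeta-y_i|^{-1}\le C\min(\log n,n/\eta)$, so the proof of lemma 3.1(b) still applies. Even terms cancel in the Taylor expansion, and
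$$\mathbb E_+S(f)-\mathbb E_-S(f)=2\sum d_i^2+o(1).$$
By the Gibbs variational inequality, the left hand side of (8) is at least $\sum d_i^2-o(1)$.

It remains to compute this sum. Put $P:=(v-G)^{-1}-v^{-1}$. For $x<x'$, partial fractions give
$$\sum_i\phi_x(y_i)\phi_{x'}(y_i)=\frac1{(2\pi i)^2}\int_{\mathcal C_x}\!d\zeta\int_{\mathcal C_{x'}}\!d\zeta'\,\frac{P(\zeta')-P(\zeta)}{\zeta-\zeta'}=\frac1{2\pi i}\int_{\mathcal C_{x'}}P+O(\eta_0\log n).$$
In each term we integrated the variable on which $P$ does not depend. The error comes from the gaps in the contours. The last integral is $X_y(x')$. The cases $x=x'$ and $x=-\infty$ follow by continuity and by direct summation. Therefore $\sum d_i^2=\sum_If_I^2X_y(I)+o(1)$, as required. ∎

### 3.3. Regular rows

Write $G_k,m_k,X_k$ for the quantities attached to $y^{(k)}$. Call row $k$ *$\delta$-regular* if every $x$ with $X_k(x)\ge X_*-\delta n$ is $\delta$-good. By lemma 3.1(b), a neighbour of a $2\delta$-regular row is $\delta$-regular.

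**Lemma 3.3.** *For $\delta$ sufficiently small, all rows $k\ge k_1$ are $2\delta$-regular with probability $1-o(1)$.*

*Proof.* We first show the following, with probability $1-o(1)$:

(∗) Whenever $\operatorname{Im}\zeta\ge\eta_0$ and $|G_k(\zeta)|\ge v/2$, there is a $w$ with $\operatorname{Im}w\ge\eta_0$, $G_n(w)=G_k(\zeta)+o(1)$ and $w=\zeta+(n-k)/G_k(\zeta)+o(n)$.

Given $\mathcal F_k$, the row $y^{(k-1)}$ is distributed as the zeros of $\sum_i e_i/(\zeta-y^{(k)}_i)$. Thus
$$G_{k-1}=G_k+\frac{G_k'}{G_k}+\frac{N'}{1+N},\qquad N:=\frac1{G_k}\sum_i\frac{e_i-1}{\zeta-y_i^{(k)}}.$$
Put $\Psi_k(\zeta):=\zeta-1/G_k(\zeta)$. Suppose that $\eta:=\operatorname{Im}\zeta\ge\eta_0/2$ and $|G_k(\zeta)|\ge v/8$. Then $\Psi_k$ lowers $\eta$ by $d:=|\operatorname{Im}G_k|/|G_k|^2\le8/v$.

We have $|G_k^{(j)}|\le j!\,|\operatorname{Im}G_k|\,\eta^{-j}$ for $j\ge1$. Also $N$ and $N'$ are conditionally centred, of sizes $(d/\eta)^{1/2}$ and $(d/\eta^3)^{1/2}$ in every $L^p$. So, with overwhelming probability,
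$$G_{k-1}(\Psi_k\zeta)-G_k(\zeta)=N'(\Psi_k\zeta)+O(n^{1/100}d/\eta^2).$$
Along an orbit which stays in this region, $\sum d/\eta^2\le C/\eta_0$ and $\sum d/\eta^3\le C/\eta_0^2$. Burkholder's inequality shows that $G$ changes by $o(1)$ along the orbit.

Since $|\Psi_k'|\le1+d/\eta$, the composed maps have polynomially bounded derivatives. A union bound over a fine net thus covers all starting levels and points.

Now take $\zeta$ as in (∗). By Rouché's theorem it has a preimage under $\Psi_{k+1}$ within distance $O(1)$. The estimate above keeps $|G|\ge v/4$ along the backward orbit, which can therefore be continued to level $n$. This gives (∗).

By (∗) and hypothesis 1.1, $G_k$ is bounded for $\operatorname{Im}\zeta\ge\eta_0$. In the closed upper half-plane, $C_\rho=v_c$ has at most one solution, $w_0$, and $w_0\ge a_+$. If there is none, all points are good. Otherwise, when $k/n\to\eta$, the point $nx$ is good unless $x$ is close to $x_0:=w_0-(1-\eta)/v_c$.

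Free compression (see [17, section 1]) gives $G_k(n\,\cdot)\to C_\rho\circ\Omega$ in probability. Here $\Omega$ is the self-map of the upper half-plane which inverts $w\mapsto w-(1-\eta)/C_\rho(w)$. By interlacing, the convergence is uniform in $k$. Hence $X_k(n\,\cdot)/n$ converges to the tail of the measure $\pi_\eta$ with Cauchy transform $(v_c-C_\rho\circ\Omega)^{-1}-v_c^{-1}$.

We have $\pi_\eta=\int\pi^w\,\pi_1(dw)$, where $\pi^w$ is the probability measure with Cauchy transform $1/(\Omega-w)$. The function $w-(1-\eta)/C_\rho(w)$ is convex on $[a_+,\infty)$. So $\Omega$ extends analytically to $(x_0,\infty)$, and exceeds $w_0$ there. Thus $\pi^w[x_0,\infty)=0$ for $w<w_0$, and
$$\pi_\eta[x_0,\infty)\le\pi_1[w_0,\infty)<\pi_1(c,\infty)=\lim X_*/n.$$
The lemma follows by compactness in $\eta$. ∎

## 4. Fluctuations of the edge

Fix distinct $r_1,\dots,r_N$, and reals $g_1,\dots,g_N$. Put $c_i:=c_n(r_i)$. In equation (2) take
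$$\gamma_n(nc_i):=n^{1/3}g_i-n\,\Xi(c_i,v),$$
and $\gamma_n:=-\infty$ elsewhere. All $\xi_j^i$ are now independent exponentials of rate $v$.

### 4.1. A family of martingales

Consider a level $k\ge k_1$ whose row is $\delta$-regular, or the level $k=0$. Extend $m_k$ and $\Xi_k$ to $\Gamma_k$ by giving them the value $j/u$ at $\langle j\rangle$. Then $X_k(\langle j\rangle)=j/v^2$, and $X_k$ increases along $\Gamma_k$.

Call $t\in\Gamma_k$ *central* if $X_k(t)\ge X_*-\delta n$, and *remote* otherwise. Choose $t_*$ with $X_k(t_*)=X_*+O(n^{1/9})$. Define a position, a height and a time by
$$\hat x(t):=\tfrac12\varepsilon^2\max\{X_k(t)-X_*,-\delta n\},\qquad h_k(t):=\varepsilon[\gamma_k(t)+m_k(t,v)],$$
$$T_k:=\frac{\partial_u^2\Xi_k(t_*,v)-2X_*/v}{2n}.$$
By lemma 3.1, $-o(1)\le T_k\le C$. Also $T_k=o(1)$ when $t_*$ is a site.

Regard $h_k$ as a function of $\hat x$. By equation (7), $h_n$ converges to the function $g$ which equals $g_i$ at $-T_c^{2/3}r_i$, and $-\infty$ elsewhere. Moreover,
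$$T_n\to T_\lambda:=\big(\tfrac12\partial_u^2\Xi+u^{-1}\partial_u\Xi\big)(c,v_c).$$

For $p,q\in\mathbb R^\ell$, put $\theta_i:=\sum_{j>i}(q_j-p_j)$ and $\Sigma:=\frac13\sum_i(p_i^3-q_i^3)$. Define
$$M_k:=\frac1Z\,\mathbb E\Big[\exp\Big(\varepsilon\sum_{i=1}^\ell q_iU_i(\langle n\rangle)-\varepsilon\sum_{i=0}^{\ell-1}\theta_iD_i\Big)\,\Big|\,\mathcal F_k\Big],$$
$$\log Z:=-n\sum_i\log\Big(1-\frac{\varepsilon q_i}v\Big)+\frac{\varepsilon^2X_*}2\sum_i(p_i^2-q_i^2)+\frac{X_*}{nv}\Sigma.$$
This is a positive martingale as $k$ decreases. Lemma 2.3 allows us to evaluate it on $\Gamma_k$.

Let $f_i$ equal $\varepsilon p_i$ up to $t_*$, and $\varepsilon q_i$ afterwards. Let $\hat{\mathbb E}$ be expectation given $\mathcal F_k$, tilted by $\exp\sum_i\int f_i\,dU_i$. Put
$$W_i(t):=\varepsilon[U_i(t)-m_k(t,v)]-\varepsilon[U_i(t_*)-m_k(t_*,v)].$$
Let $B_1,\dots,B_\ell$ be independent two-sided Brownian motions of variance $2$, with $B_i(0)=0$. Give $B_i$ drift $2p_i$ on $x<0$ and $2q_i$ on $x>0$. Define
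$$\mathcal D(h,B):=\theta_0\sup(h+B_1)+\sum_{i=1}^{\ell-1}\theta_i\sup(B_{i+1}-B_i),\qquad\Phi(h;p,q):=\mathbb Ee^{-\mathcal D(h,B)}.$$
Define $\mathcal D(h_k,W)$ in the same way on $\Gamma_k$, using $W_{i+1}(t)-W_i(t-)$. Call $(p,q)$ *nested* if $p_1<\dots<p_\ell<q_\ell<\dots<q_1$.

**Lemma 4.1.** *The following hold uniformly over such levels and rows.*

*(a) $M_k=(1+o(1))\,e^{T_k\Sigma}\,\hat{\mathbb E}e^{-\mathcal D(h_k,W)}$.*

*(b) Under $\hat{\mathbb E}$, $W$ converges in law to $B$, locally uniformly in $\hat x$. It has bounded exponential moments on bounded intervals, and $\sup(W_1-C|\hat x|)$ is tight.*

*(c) If $(p,q)$ is nested, then the position $\hat x$ of the supremum of $W_{i+1}(t)-W_i(t-)$ is tight.*

*Proof.* Use corollary 2.4(b), and apply lemma 3.2 to the last strip, then to the preceding one, and so on. All the rows involved are neighbours of $y^{(k)}$, so lemma 3.1 lets us use $m_k$ throughout. At the sites, the formula for $\Lambda$ is exact. Thus
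$$\log\mathbb E\Big[\exp\sum_i\int f_i\,dU_i\,\Big|\,\mathcal F_k\Big]=\sum_i\Lambda(f_i)+o(1).\tag{9}$$
This holds for any step functions of size $O(\varepsilon)$ with central jumps.

Consider (a). The exponent in $M_k$ is
$$\sum_i\int f_i\,dU_i+\varepsilon\theta_0m_k(t_*,v)-\mathcal D(h_k,W)+O(\varepsilon).$$
Also
$$\Lambda(f_i)=-n\log(1-\varepsilon q_i/v)-\int_{\varepsilon p_i}^{\varepsilon q_i}m_k(t_*,v-s)\,ds.$$
Replace $m_k$ by $\Xi_k$, and expand it to second order in $s$. This gives (a).

Consider (b) and (c). Put $\psi(I,s):=\varepsilon[m_k(I,v-\varepsilon s)-m_k(I,v)]$. This is additive in $I$ and increasing in $s$. Hence $|\psi(I,s)|\le|\psi(\Gamma_k,s)|\le C|s|n^{1/3}$. If $I$ is central, of $\hat x$-length $d$, then lemma 3.1 gives
$$\psi(I,s)=2sd\,(1+O(\varepsilon s))+O(\varepsilon n^{1/9}).$$
Equation (9) therefore gives convergence of the finite-dimensional distributions.

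Let $I$ lie on one side of $t_*$, and let $s_i$ be $p_i$ or $q_i$ accordingly. Write $W_i(I)$ for the increment over $I$. Lemma 3.2(a) and equation (9) give
$$\log\hat{\mathbb E}\exp\sum_ib_iW_i(I)\le\sum_i\int_{s_i}^{s_i+b_i}\psi(I,s)\,ds+\text{error}.\tag{10}$$
The error is $o(1)$ if $I$ is central and $|b_i|\le n^{1/10}$. By lemma 3.1(a), it is $o(n^{1/3})$ for any $I$ when the $b_i$ are bounded.

It suffices to consider the $O(n)$ sites and integer points of $[-Cn,Cn]$. Indeed, $W$ is $\varepsilon$-Lipschitz on $\mathbb R$, and the strips leave this range with exponentially small probability.

By (10), a central increment of length $d\le1$ exceeds $s$ in modulus with probability at most $C\exp(-\min(s^2/d,\,sn^{1/10})/C)$. Use dyadic chaining down to $d=n^{-1/5}$, and a union bound over the remaining points. This gives asymptotic equicontinuity, and bounded exponential moments for the oscillation on each unit interval. Also, (10) gives $\log\hat{\mathbb E}e^{W_1(t)}\le C(1+|\hat x(t)|)$ for every $t$. Summing over the unit intervals and the remote points gives (b).

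For (c), apply (10) to $\delta'(W_{i+1}-W_i)$, with $\delta'>0$ small. The central part of $I$ contributes at most $-|\hat x|/C$, since the drifts separate. The remote part contributes at most $0$, since $\psi$ increases in $s$. Now sum as before. ∎

### 4.2. Stopping

For $A>0$, let $\mathcal K_A$ be the set of upper semi-continuous $h:\mathbb R\to[-\infty,\infty)$ with $h(x)\le A-x^2/A$ and $\sup h\ge-A$. We use local convergence of hypographs, under which the space of all upper semi-continuous functions with values in $[-\infty,\infty]$ is compact.

Put $\mathcal E_k(j):=\sup_t[h_k(t)+j|\hat x(t)|]$. Fix a large $A$, and let $J_n\to\infty$ sufficiently slowly. Let $\tau$ be the first level, counting downwards, at which one of the following occurs:

1. $k=k_1$.
2. Row $k$ is not $2\delta$-regular.
3. $\mathcal E_k(j)>A+C_0j^2$ for some $1\le j\le J_n$.
4. $\sup h_k<-2A$.

Note that row $\tau$ is always $\delta$-regular.

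**Lemma 4.2.** *For $C_0$ sufficiently large:*

*(a) $\mathbb P(\tau>k_1)\le Ce^{-A/2}+o(1)$.*

*(b) Every subsequential limit $(h,T)$ of $(h_\tau,T_\tau)$ takes values in $\mathcal K_{A'}\times[0,C]$, for some constant $A'$. For all $\ell$, and all nested $(p,q)$,*
$$\mathbb E\big[e^{T\Sigma}\,\Phi(h;p,q)\big]=e^{T_\lambda\Sigma}\,\Phi(g;p,q).\tag{11}$$

*Proof.* We first show:

(i) The probability of stopping through condition 3 is at most $Ce^{-A}$.

(ii) With probability $1-o(1)$, $\mathcal E_\tau(j)\le A+1+9C_0j^2$ for all $1\le j\le J_n/3$.

(iii) Always, $h_\tau\ge-2A-1$ at some point with $|\hat x|\le3A+C_0+1$.

Consider (i). Take $\ell=1$. Let $M^+$ and $M^-$ correspond to $(p,q)=(j+2,j+1)$ and $(p,q)=(-j-1,-j-2)$. In both cases $e^{-\mathcal D}=e^{\sup(h_k+W_1)}$.

Jensen's inequality and (10), with $b_1=\mp1$, give $\hat{\mathbb E}W_1(t)\ge j|\hat x(t)|-1$. This holds after $t_*$ for $M^+$, and before $t_*$ for $M^-$. In the second case the remote part of $I$ has the favourable sign. Applying Jensen's inequality again,
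$$\mathcal E_k(j)\le\log\max(M_k^+,M_k^-)+Cj^2.$$
Also $M_n^\pm\le e^{Cj^2}$, by (10). Doob's inequality, summed over $j$, gives (i).

Consider (ii). By equation (3), $H_k$ is the limit in law of strips of rate $u\downarrow0$ on $y^{(k)}$. So lemma 3.2(a) gives
$$\mathbb E[e^{-vH_k(I)/2}\mid\mathcal F_k]\le e^{-v\,m_k(I,v/2)/2}.$$
Hence, with probability $1-o(1)$, $H_k(I)\ge m_k(I,v/2)-\log^2n$ for all $k$ and all intervals $I\subset(-\infty,Cn]$. Equation (2) then gives, for every $u\ge v/2$,
$$\gamma_{k-1}(x')+m_k(x',u)\le\sup_{x\ge x'}[\gamma_k(x)+m_k(x,u)]+\log^2n.$$
This includes $x'=-\infty$, which corresponds to the new site $\langle k\rangle$.

Take $u=v-\varepsilon j$ when $x'$ comes after $t_*$, and $u=v$ otherwise. By lemma 3.1, passing from row $k$ to row $k-1$ changes $\varepsilon m$ and $\hat x$ by $o(1+|\hat x|)$. Therefore $\mathcal E_{k-1}(j)\le\mathcal E_k(3j)+1$. Apply this with $k=\tau+1$.

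Consider (iii). Conditions 3 and 4 fail at level $\tau+1$, so there is such a point at that level. Now use $\gamma_\tau\ge\gamma_{\tau+1}$ and lemma 3.1(b).

Consider (a). Suppose that condition 4 and the bound in (ii) both hold. Averaging them gives $h_\tau\le-A/2+Cj^2-j|\hat x|/2$. Fix a large $j$, and take $\ell=1$ and $(p,q)=(0,1)$. Lemma 4.1 gives $M_\tau\ge e^{A/2}/C$, whereas $\mathbb EM_\tau=M_n\le C$. Together with (i) and lemma 3.3, this proves (a).

Consider (b). Optimising over $j$ in (ii), and using (iii), gives $h\in\mathcal K_{A'}$. For nested $(p,q)$, all the $\theta_i$ are positive. Then (iii) and lemma 4.1 show that $M_\tau$ is bounded by a constant.

By (ii) and lemma 4.1(b,c), all the suprema in $\mathcal D$ are localised. Hence $M_\tau$ converges in law to $e^{T\Sigma}\Phi(h;p,q)$. Passing to the limit in $\mathbb EM_\tau=M_n$ gives (11). ∎

### 4.3. Identification of the limit

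Put $\mathcal A_t(x):=t^{1/3}\mathcal A(t^{-2/3}x)-x^2/t$, and
$$\mathsf F_t(h,s):=\mathbb P\big(\sup(h+\mathcal A_t)\le s\big).$$
We recall the formula for this function from [16, section 4]; see also [24].

Let $\mathsf b$ be a driftless Brownian motion of variance $2$, and let $\tau_\pm:=\inf\{x\ge0:\mathsf b(x)\le h(\pm x)\}$. For a function $\phi(x,z)$, put $\phi^\pm(z):=\mathbb E_z[\phi(\tau_\pm,\mathsf b(\tau_\pm));\tau_\pm<\infty]$. Define
$$\langle\phi,\psi\rangle_h:=\int_{\mathbb R}\big[\phi^-(z)\psi(0,z)+\phi(0,z)\psi^+(z)-\phi^-(z)\psi^+(z)\big]\,dz,$$
$$\mathsf e_w(x,z):=e^{wz-w^2x},\qquad\mathsf a_{t,r}:=\frac1{2\pi i}\int e^{tw^3/3-rw}\,\mathsf e_w\,dw,$$
where $w$ runs upwards along $2+e^{\pm i\pi/4}\mathbb R_+$. Then, for $h\in\mathcal K_A$ and $t>0$,
$$\mathsf F_t(h,s)=\det(I-K_t^h)_{L^2(s,\infty)},\qquad K_t^h(r,r'):=\langle\mathsf a_{t,r},\mathsf a_{t,r'}\rangle_h.\tag{12}$$

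**Lemma 4.3.** *Let $(h,T)$ be as in lemma 4.2(b). Then $\mathbb E\,\mathsf F_{t+T}(h,s)=\mathsf F_{t+T_\lambda}(g,s)$ for all $t>0$ and all $s$.*

*Proof.* Write $\Phi_1$ for $\Phi$ when $\ell=1$. We show, uniformly for $h\in\mathcal K_{A'}$:

(i) For nested $(p,q)$, $\Phi(h;p,q)=\theta_0\cdots\theta_{\ell-1}\det\big[\Phi_1(h;p_i,q_j)/(q_j-p_i)\big]$.

(ii) $\Phi_1(h;p,q)$ extends to an entire function of $(p,q)$, and is locally bounded.

(iii) $\langle\mathsf e_p,\mathsf e_{-q}\rangle_h=\Phi_1(h;p,q)/(p-q)$ when $p$ and $-q$ lie on the contour. This quantity is $O(e^{C|p|^3+C|q|^3})$.

(iv) $K_t^h(r,r')$ is analytic for $t$ near $(0,\infty)$. It is $O(e^{-r-r'})$ for $r,r'\ge s$, locally uniformly in $t$.

These imply the lemma. By (i), (ii) and analytic continuation, equation (11) gives
$$\mathbb E\Big[e^{T\Sigma}\det\frac{\Phi_1(h;p_i,q_j)}{p_i-q_j}\Big]=e^{T_\lambda\Sigma}\det\frac{\Phi_1(g;p_i,q_j)}{p_i-q_j}$$
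for complex $p,q$. When $t$ is large, (iii) allows us to integrate this along the contours. So the expected minors of $K^h_{t+T}$ equal the minors of $K^g_{t+T_\lambda}$. By (iv), this extends to all $t>0$, and Hadamard's bound lets us sum the Fredholm series.

Consider (i). Integrating over the successive gaps gives
$$\frac{\Phi(h;p,q)}{\theta_0\cdots\theta_{\ell-1}}=\int_{\mathbb R^\ell}e^{\sum(q_i-p_i)z_i}\,\mathbb P\big(-h>z_1+B_1>\dots>z_\ell+B_\ell\big)\,dz.$$
Let $P_q(z)$ be the probability that a path of drift $2q$, started at $z$, stays below $-h$ on $x\ge0$. Apply the Karlin-McGregor formula [14] and Girsanov's theorem on $[0,L]$, and let $L\to\infty$. The drifts are strictly ordered, so the half-line $x\ge0$ contributes
$$e^{-\sum q_iz_i}\det\big[e^{q_jz_i}P_{q_j}(z_i)\big].$$
The other half-line contributes the analogous expression with $-p$. Andréief's identity gives (i).

Consider (ii). Let $\Phi_1^L$ be obtained by restricting the supremum to $[-L,L]$, with $L$ large. By Girsanov's theorem, it is the driftless expectation of
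$$\exp\Big((p-q)\sup_{[-L,L]}(h+B)+qB(L)-pB(-L)-(p^2+q^2)L\Big),$$
which is entire. The suprema for $L$ and $L+1$ differ with probability at most $e^{-L^3/C}$. Cauchy-Schwarz then gives $|\Phi_1^{L+1}-\Phi_1^L|\le e^{CL-L^3/C}$, locally uniformly. This is summable.

Consider (iii). For real $p>0>q$,
$$\frac{\Phi_1(h;p,q)}{p-q}=\int e^{(p-q)z}\,\mathbb P(\sup(h+B_1)\ge z)\,dz.$$
Inclusion-exclusion over the two half-lines, and Girsanov's theorem, give the identity.

For $w$ on or to the right of the contour, $|\mathsf e_w|\le e^{C|w|}\mathsf e_1$ on the hypograph. The parabolic bound on $h$ also gives
$$\mathsf e_1^\pm(z)\le C\exp\big(z-z_+^{3/2}/C\big).\tag{13}$$
These two bounds give the growth estimate, and show that the left hand side of (iii) is analytic. So the identity extends.

Consider (iv). On the hypograph, $|\mathsf a_{t,r}|\le Ce^{-2r}\mathsf e_1$. Also,
$$|\mathsf a_{t,r}(0,z)|=\big|t^{-1/3}\mathrm{Ai}(t^{-1/3}(r-z))\big|\le C\exp\big(z-r+C|\operatorname{Im}t|\,z_+^{3/2}\big).$$
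Combine these with (13), taking $|\operatorname{Im}t|$ small. ∎

### 4.4. Proof of theorem 1.1

Define $a_n:=\varepsilon[\alpha(j)-j/v-nR_n(v)]$, as a function of $x=\varepsilon^2(j-k_*)/(2v^2)$. This coordinate agrees with $\hat x$ at central sites, and is comparable to it elsewhere. Put
$$T_\mu:=\tfrac12R''(v_c)+R'(v_c)/v_c>0,\qquad\text{so that}\qquad T_\lambda+T_\mu=T_c.$$
Lemma 5.1 shows that $a_n\to\mathcal A_{T_\mu}$ locally uniformly, and that $a_n$ has a tight linear upper bound.

By corollary 2.4(a),
$$P_n:=\mathbb P\big(Y(nc_i)\le nR_n(v)+n\Xi(c_i,v)-n^{1/3}g_i\text{ for all }i\big)=\mathbb P\big(\sup(h_0+a_n)\le0\big).$$
The argument for lemma 4.2(i), applied at level $0$, shows that each $\mathcal E_0(j)$ is tight. So the last supremum is localised. On $\{\tau=k_1\}$, $h_0$ and $h_\tau$ agree on bounded intervals, and $T_\tau=o(1)$.

Now use the independence of $a_n$, and the continuity of (12) in $s$. Along any subsequence as in lemma 4.2(b),
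$$\limsup\big|P_n-\mathbb E\,\mathsf F_{T_\mu+T}(h,0)\big|\le Ce^{-A/2}.$$
By lemma 4.3, the expectation equals $\mathsf F_{T_c}(g,0)$. Letting $A\to\infty$,
$$P_n\to\mathbb P\big(T_c^{1/3}(\mathcal A(-r_i)-r_i^2)\le-g_i\text{ for all }i\big).$$

Finally, $\partial_c\partial_u\Xi$ is continuous, and equals $\omega_c$ at $(c,v_c)$. Expanding the minimum in the definition of $\mathcal Y_n$ gives
$$n\mathcal Y_n(c_i)=nR_n(v)+n\Xi(c_i,v)-(T_cn)^{1/3}r_i^2+o(n^{1/3}).$$
The theorem follows, since the $g_i$ are arbitrary and $\mathcal A$ is reversible. ∎

## 5. Appendix

### 5.1. The rightmost particles of a uniform pattern

Here we prove the real analogue of the edge limit of [7], in the form used above.

**Lemma 5.1.** *$a_n\to\mathcal A_{T_\mu}$ in law, locally uniformly. Moreover $\sup_xa_n(x)/(1+|x|)$ is tight.*

*Proof.* We first consider finite-dimensional distributions. Put $P(z):=\prod_i(z-\mu_i)$. By [17], the pattern is determinantal, with kernel
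$$K(j,y;j',y')=\frac{(n-j')!}{(n-j-1)!}\oint\!\!\oint\frac{(z-y)^{n-j-1}P(w)}{(w-y')^{n-j'+1}P(z)}\frac{dz\,dw}{(2\pi i)^2(w-z)}-1_{j<j'}\frac{(y'-y)_+^{j'-j-1}}{(j'-j-1)!}.$$
The $z$-contour passes through $y$ and encloses the $\mu_i>y$. The $w$-contour encloses both this contour and $y'$.

Put $\eta:=k_*/n$, $w_0:=C_{\sigma_n}^{-1}(v)$ and $\chi:=w_0-(1-\eta)/v$. After rescaling by $n$, the phase is
$$f(w):=\int\log(w-x)\,\sigma_n(dx)-(1-\eta)\log(w-\chi).$$
It has a double critical point at $w_0$. Comparing residues,
$$f'(w)=\frac{(w-w_0)^2}{(w-\chi)^2}\int\frac{(x-\chi)^2}{(x-w_0)^2}\,\frac{\sigma_n(dx)}{w-x}.$$

Let $\tilde f(w):=\int_{w_0}^w(\zeta-w_0)^{3/2}(\zeta-\chi)^{-2}d\zeta$. Then $f'/\tilde f'$ has positive real part in the upper half-plane. So $\operatorname{Re}f$ is strictly monotone along the steepest paths of $\tilde f$.

Up to a positive factor, $\tilde f=2s+s/(1+s^2)-3\arctan s$, where $s^2=(w-w_0)/(w_0-\chi)$. Its real part is $0$ on $(\chi,w_0)$, and $-3\pi/2$ on $(-\infty,\chi)$. Hence the descent path leaving $w_0$ at angle $2\pi/5$ ends on $(-\infty,\chi)$. The ascent path leaving at angle $4\pi/5$ reaches $\chi$ vertically. We use these paths and their conjugates for $w$ and $z$ respectively, separated by $\varepsilon$ near $w_0$.

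Replace a short final piece of the $z$-path by a vertical segment ending at $y/n$. The equation $f'(w_0)=0$ forces the mass of $\sigma$ at the limit of $\chi$ to be less than the limit of $1-\eta$. So $|z-y|^{n-j-1}/|P(z)|$ decreases down this segment. Therefore only a neighbourhood of $w_0$ contributes.

Now substitute
$$j=k_*+2v^2n^{2/3}x,\qquad y=nR_n(v)+j/v+n^{1/3}a,\qquad z=nw_0+n^{2/3}Z/|C_{\sigma_n}'(w_0)|,$$
and similarly for $j',y',w$. Taylor's and Stirling's formulas show that $n^{1/3}v^{j'-j}e^{-v(y'-y)}K$ converges to
$$\iint\frac{e^{T_\mu W^3/3+x'W^2-a'W}}{e^{T_\mu Z^3/3+xZ^2-aZ}}\frac{dZ\,dW}{(2\pi i)^2(W-Z)}-1_{x<x'}\frac{e^{-(a'-a)^2/4(x'-x)}}{\sqrt{4\pi(x'-x)}},$$
locally uniformly in $a,a'$. This is the extended Airy kernel [23], scaled so that the top line is $\mathcal A_{T_\mu}$.

Integrating $K$ along the diagonal, the mean number of particles to the right of $y$ on row $j$ is
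$$\oint\!\!\oint\Big(\frac{z-y}{w-y}\Big)^{n-j}\frac{P(w)}{P(z)}\frac{dz\,dw}{(2\pi i)^2(w-z)^2}.$$
The same contours show that this converges to its Airy counterpart. So no particle escapes to $+\infty$, and the finite-dimensional distributions of $a_n$ converge.

It remains to control the path. Given the other particles, $\alpha$ is a uniform increasing sequence conditioned to lie above a barrier. By FKG, between two given values it dominates the unconditioned sequence, which is the bridge of an exponential random walk. This remains true when an end-point is a stopping index determined from outside the interval.

Suppose that $a_n(x)>a_n(x_0)+M(x-x_0)$ for some $x\ge x_0+1$. Apply the domination between $x_0$ and the last such $x$. With conditional probability at least $1/2$, we get $a_n(x_0+1)\ge a_n(x_0)+M-C$. This is unlikely when $M$ is large. Together with the mirror image argument, and since $x_0$ is arbitrary, this gives the linear upper bound.

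Finally, divide $[-L,L]$ into cells of length $d$, and restrict to the event that $\sup_{[-L,L]}a_n\le M$ and $a_n(L+1)\ge-M$. Suppose that the two ends of a cell differ by at most $s$, but that $a_n$ deviates by $2s$ from its initial value inside the cell. Then $a_n$ falls by at least $s$, either from the left end or from its first such deviation. For small $d$, domination bounds the probability of this by $Ce^{-s^2/Cd}$. Sum over the cells and let $d\to0$. Since $\mathcal A_{T_\mu}$ is continuous, the convergence is locally uniform. ∎
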